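\documentclass[12pt]{amsproc}
\usepackage{amsmath,amssymb}
\newcommand{\stm}[1]{\bigskip\noindent{\bf #1}}
\newcommand{\pf}{\medskip\noindent{\bf Proof.} }
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Coronas Without Automorphisms]{Countably Degree-1 Saturated Coronas Without Automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, in ZFC, a separable non-unital $C^*$-algebra whose corona has no automorphism except the identity. This disproves the conjecture of Coskey and Farah that under the Continuum Hypothesis all such coronas have nontrivial automorphisms, and it answers a question of Farah and Hart. More generally, every countable group is the full automorphism group of a corona. We also show that the corona of an exponential Julia set has only trivial automorphisms, and that one of Voiculescu's countably degree-1 saturated analogues of the Calkin algebra has no automorphism except the identity.
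\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Farah and Hart \cite{FH} showed that the corona $M(A)/A$ of a $\sigma$-unital $C^*$-algebra is countably degree-1 saturated. Voiculescu \cite{Vo} obtained the same property for the analogues $\cE/\cK(\tau;\cI)$ of the Calkin algebra which come from commutants modulo normed ideals. A main reason for the interest in saturation is that it produces automorphisms. Under the Continuum Hypothesis (CH), a fully countably saturated $C^*$-algebra of density $\aleph_1$ has $2^{\aleph_1}$ of them. Farah and Hart asked whether CH gives this many for the corona of every separable non-unital $C^*$-algebra \cite[\S2.4]{FH}.

Coskey and Farah \cite{CF} conjectured that under CH every such corona has nontrivial automorphisms, and that under forcing axioms none has. Here an automorphism is trivial if its graph lifts to a Borel set in the strict topology. The second conjecture was proved by Vignati \cite{Vi2}, following Farah's theorem on the Calkin algebra \cite{Fa}. The first is known for $c_0$ \cite{Ru}, for the compact operators \cite{PW}, and for all simple and all stable algebras \cite{CF}. It is known for $C_0(X)$ when $X$ is a half-line (Yu, see \cite{Ha}), is exhausted by compact sets with boundaries of bounded finite size \cite{FS}, or is a manifold \cite{Vi1}. A survey is \cite{FGVV}.

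We show that the first conjecture is false, and that countable degree-1 saturation need not produce a single automorphism. All our results are theorems of ZFC. The main one (Theorem~3.3) is that {\em for every countable group $\Gamma$ there is a connected, locally connected, locally compact, second countable space $X$ such that the automorphism group of $C_b(X)/C_0(X)$ is $\Gamma$}. The conjecture also fails for a classical subset of the plane, the Julia set of $\lambda e^z$ with $0<\lambda<1/e$ (Theorem~4.3). In Voiculescu's setting we find $\tau$ and $\cI$ satisfying the hypotheses of \cite{Vo} for which $\cE/\cK(\tau;\cI)$ has no automorphism except the identity (Theorem~5.4).

It does not suffice to make $X$ itself rigid, since a disjoint sum of compact spaces always has a countably saturated corona. What we use is that an unbounded piece of $X$ is individually visible in the corona. The corona can therefore remember an infinite set of such pieces exactly, and not just modulo finite sets. If it can also detect where the pieces begin, and if the beginnings are dense, an automorphism has no freedom left.

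Six sections follow.

Section~1 collects background and gives a criterion for an automorphism to be trivial.

Section~2 constructs the spaces and computes the line bundles on their remainders. Making a space rigid by densely many different decorations, and realizing groups through Cayley graphs, are old ideas; see de~Groot \cite{dG}. $K$-theoretic obstructions to saturation were found by Phillips (see \cite{FH}) and by Farah and Hirshberg \cite{FHi}.

Section~3 determines the automorphism groups.

Section~4 treats the Julia set, with projections in the role of line bundles. The arguments about continua are modelled on the standard ones for the half-line \cite{Ha}.

Section~5 treats $\cE/\cK(\tau;\cI)$ by way of Higson coronas of trees. Rigidity theorems for Higson coronas were proved under forcing axioms by Vignati \cite{Vi3}. Our use of a direct sum of representations of a Kazhdan group goes back to Wassermann \cite{Wa}.

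Section~6 states some remaining questions.

\section{Preliminaries}

Let $X$ be a noncompact, locally compact, second countable Hausdorff space. The corona $C_b(X)/C_0(X)$ of $C_0(X)$ is $C(X^*)$, where $X^*=\beta X\setminus X$, and its automorphisms correspond to the homeomorphisms of $X^*$. Bounded continuous functions are extended to $\beta X$ without change of notation. For closed $F\subset X$ let $F^*$ be the intersection of $X^*$ with the closure of $F$ in $\beta X$. Then $C(F^*)=C_b(F)/C_0(F)$, and $F\mapsto F^*$ preserves finite unions and intersections. Each point of $F^*\setminus H^*$ lies in $F_1^*$ for some closed $F_1\subset F\setminus H$.

We call a homeomorphism $h$ of $X^*$ {\em trivial} if it is induced by a homeomorphism $\theta$ between the complements of two compact subsets of $X$. This means that $\theta$ and $\theta^{-1}$ preserve convergence to infinity and that $f\circ\theta$ represents $f\circ h$ for all $f\in C_b(X)$. There are at most $2^{\aleph_0}$ such $h$, and they are trivial in the sense of \cite{CF}.

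Vector bundles are complex and carry hermitian metrics. Cohomology is integral \v{C}ech cohomology, and $\Pic$ is the group of isomorphism classes of line bundles. If $Z$ is a separable metric space with $\dim Z\le 2k-1$, every continuous map from a closed subset of $Z$ to $S^{2k-1}$ extends to $Z$ \cite[Ch.~VI]{HW}. Applying this successively to the members of a locally finite closed trivializing cover, we get:

\medskip\noindent
(E) {\em If $\dim Z\le 2k-1$, a unit section of a rank $k$ bundle, given on a closed subset of $Z$, extends to a unit section on $Z$.}

\stm{1.1. Lemma.} {\em Let $X$ be finite-dimensional. Then $\Pic(X^*)$ is the group of line bundles defined outside a compact subset of $X$, modulo isomorphism outside a compact subset. For closed $F\subset X$, a finite direct sum of line bundles has a unit section over $F^*$ if and only if the sum of their representatives has one over $F\setminus K$ for some compact $K$.}

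\pf A projection in $M_k(C(X^*))$ lifts to a function which is projection-valued outside a compact set. Isomorphisms and unit sections lift to isomorphisms and nonvanishing sections outside a compact set. Conversely, by (E) a line bundle is generated by finitely many sections, so it is given by a projection-valued function. An isomorphism of bundles can be made unitary by polar decomposition. Unitary isomorphisms and unit sections are bounded, so they pass to the corona.\qed

\bigskip
A sequence of sets {\em converges} to a point if every neighbourhood of the point contains all but finitely many of the sets. Call a family $(A_i)_{i\in I}$ of nonempty compact subsets of $X$ {\em fine} if it has two properties. First, every nonempty open set contains $A_i$ for infinitely many $i$. Second, every sequence of distinct indices has a subsequence along which $A_i$ converges to a point of $\hat X=X\cup\{\infty\}$.

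\stm{1.2. Lemma.} {\em Let $h$ be a homeomorphism of $X^*$ and let $(A_i)_{i\in I}$, $(B_i)_{i\in I}$ be fine. Assume, for every sequence of distinct indices, that $A_{i_n}\to\infty$ if and only if $B_{i_n}\to\infty$, and that in this case
\[
h\Big(\big(\textstyle\bigcup_n A_{i_n}\big)^*\Big)\cap\big(\bigcup_n B_{i_n}\big)^*\ne\emptyset .
\]
Then $h$ is trivial. It is induced by a map $\theta$ such that each $(x,\theta(x))$ is the limit of a sequence of sets $A_{i}\times B_{i}$.}

\pf Let $\hat R\subset\hat X\times\hat X$ be the set of limits of $A_{i_n}\times B_{i_n}$ along sequences of distinct indices. It is closed, it projects onto both factors, and $(\infty,\infty)$ is its only point with an infinite coordinate. So both projections of $R=\hat R\cap(X\times X)$ to $X$ are proper and onto.

Let $f,f'\in C_b(X)$ with $f'=f\circ h$ on $X^*$. We claim that
\begin{equation}\label{e1}
f'(x)-f(y)\to0\quad\text{as }(x,y)\to\infty\text{ in }R.
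\end{equation}
Otherwise there are $(x_n,y_n)\to\infty$ in $R$ with $f'(x_n)\to\alpha$ and $f(y_n)\to\beta\ne\alpha$. Choose distinct $i_n$ with $A_{i_n}\times B_{i_n}$ so close to $(x_n,y_n)$ that these sets tend to infinity, $|f'-f'(x_n)|<1/n$ on $A_{i_n}$, and $|f-f(y_n)|<1/n$ on $B_{i_n}$. Then $f'=\alpha$ on $(\bigcup A_{i_n})^*$ and $f=\beta$ on $(\bigcup B_{i_n})^*$, contrary to the hypothesis.

Suppose $(x_n,y_n)$ and $(x_n,y'_n)$ are in $R$, with $x_n\to\infty$ and $y_n\ne y_n'$. Along a subsequence $\{y_n\}$ and $\{y_n'\}$ are disjoint closed sets, and a function $f$ separating them contradicts \eqref{e1}. So the fibres of the first projection are singletons outside a compact set $K$. By symmetry the same holds for the second projection, after enlarging $K$. Since both projections are closed maps, $\{(x,y)\in R: x,y\notin K\}$ is the graph of a homeomorphism $\theta$ between complements of compact sets. By \eqref{e1}, $\theta$ induces $h$.\qed

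\bigskip
Finally we recall the setting of \cite{Vo}. Let $\tau$ be a finite tuple of hermitian operators on a separable Hilbert space $\cH$, and let $\cI$ be a symmetrically normed ideal. The algebra $\cE(\tau;\cI)$ consists of the bounded operators which commute with $\tau$ modulo $\cI$. Its ideal of compact operators is $\cK(\tau;\cI)$, and the quotient is $\cE/\cK(\tau;\cI)$. The condition $k_\cI(\tau)=0$ means that there are finite rank operators $0\le A_N\uparrow I$ whose commutators with $\tau$ tend to $0$ in the norm of $\cI$. If it holds and the finite rank operators are dense in $\cI$, then $\cE/\cK(\tau;\cI)$ is a countably degree-1 saturated $C^*$-algebra \cite[2.5 and 3.3]{Vo}.

\section{Tubes and line bundles}

Fix a countable group $\Gamma$, and let $p_1<p_2<\dots$ be the odd primes. Give the lens space $S^\infty/(\Z/p_n)$ its usual structure with one cell in each dimension. Let $M_n$ be its $6$-skeleton, $P_n$ its $4$-skeleton and $o$ its $0$-cell. Then
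\[
H^*(M_n)=\Z[\chi]/(p_n\chi,\chi^4),\qquad H^*(P_n)=\Z[\chi]/(p_n\chi,\chi^3),
\]
where $\chi$ has degree $2$ and is compatible with restriction \cite[Examples 2.43 and 3.41]{Hat}. The $n$-th {\em tube} is
\[
(M_n\times\{0\})\cup(P_n\times[0,\infty)).
\]
Its {\em head} is $M_n\times\{0\}$, its {\em cross-sections} are the sets $P_n\times\{u\}$, and its {\em axis} is $\{o\}\times[0,\infty)$.

Let $E$ be a connected locally finite graph on which $\Gamma$ acts freely and properly. For instance, list $\Gamma$ as $g_1,g_2,\dots$, with repetitions allowed, and join each $(\gamma,k)\in\Gamma\times\N$ to $(\gamma,k+1)$ and to $(\gamma g_k,k+1)$. If $\Gamma$ is trivial, $E$ may be a point. Let $\ell$ be the distance from a fixed vertex, and put
\[
X_0=E\times[0,\infty),\qquad t(e,s)=\ell(e)+s.
\]
The function $t$ is proper.

We construct $\Gamma$-spaces $X_0\subset X_1\subset\dots$ with proper equivariant retractions $X_n\to X_{n-1}$ whose fibres are connected. A {\em ray} in $X_n$ is a closed embedding of $[0,\infty)$ whose composition with the retraction onto $X_0$ has the form $u\mapsto(e,s(u))$, with $s$ nondecreasing. Every point of $X_0$ is the origin of a ray.

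Given $X_{n-1}$, choose a point $x_n\in X_{n-1}$ and a ray $\rho_n$ with origin $x_n$. For each $i=(n,\gamma)$ with $\gamma\in\Gamma$, attach a copy $T_i$ of the $n$-th tube by identifying $(o,u)$ with $\gamma\rho_n(u)$. These tubes lie over distinct points of a discrete orbit in $E$, so they are disjoint and form a locally finite family. The result is $X_n$, and the retraction sends $(y,u)\in T_i$ to $\gamma\rho_n(u)$. Every point of $T_i$ is again the origin of a ray: follow an arc in its cross-section, or in the head, to the axis, and then follow the axis.

Since each $X_m$ is separable, we can make the choices so that, for every $m$, every nonempty open subset of $X_m$ contains $x_n$ for infinitely many $n>m$. Let
\[
X=\varprojlim X_n ,
\]
with projections $\pi_n:X\to X_n$. We regard $X_n$ as a retract of $X$ and extend $t$ to $X$ by means of $\pi_0$. We write $X[a,b]$, $X[a,\infty)$ and $X_n[a,b]$ for the parts of $X$ and $X_n$ on which $t$ lies in the indicated interval.

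Put $I=\N\times\Gamma$. For $i=(n,\gamma)$ we call $n$ the {\em stage} of $i$ and write
\[
p_i=p_n,\qquad t_i=t(\gamma x_n),\qquad D_i=\pi_{n-1}^{-1}(\gamma x_n).
\]
The compact set $D_i$ contains the head of $T_i$. We have $t=t_i$ on $D_i$ and $t\ge t_i$ on $T_i$. Call $S\subset I$ {\em sparse} if $\{i\in S:t_i\le b\}$ is finite for every $b$. Each set $\{n\}\times\Gamma$ is sparse.

\stm{2.1. Proposition.} {\em The space $X$ is locally compact, second countable, locally connected and $6$-dimensional, and $\Gamma$ acts on it freely and properly. Each $X[a,\infty)$ is connected, and hence so are $X$ and $X^*$. The family $(D_i)_{i\in I}$ is fine.}

\pf The maps $\pi_n$ are proper, and their fibres are inverse limits of continua. So preimages of connected sets are connected. This applies to the sets $X_0[a,\infty)$. It also gives local connectedness, since each $X_n$ is locally connected and the sets $\pi_n^{-1}(U)$, with $U$ open, form a base. Each $X[0,b]$ is an inverse limit of compact spaces of dimension at most $6$, and $X$ contains $M_1$, so $\dim X=6$. The action is free and proper because $X$ maps equivariantly to $E$.

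If $U\subset X_m$ is open, $n>m$ and $x_n\in U$, then $D_{(n,1)}\subset\pi_m^{-1}(U)$. This gives the first property of a fine family. For the second, take a sequence of distinct indices along which $t_i$ is bounded. Then the stages tend to infinity, so for each $m$ the sets $\pi_m(D_i)$ are eventually single points. By compactness a subsequence of the $D_i$ converges to a point of $X$.\qed

\bigskip
Let $G$ be the group of those $r\in\prod_{i\in I}\Z/p_i$ whose support is sparse. Each $r\in G$, with support $S$, determines a line bundle $\xi_r$ on $X$ as follows. Let $\eta_n$ be the line bundle on $X_n$ obtained by taking, on each $T_i$ with $i\in S$ of stage $n$, the pull-back of a line bundle on $M_n$ with Chern class $r_i\chi$. We trivialize it along the axes and extend it trivially to the rest of $X_n$. Let $\zeta_0$ be trivial, and let $\zeta_n$ be the tensor product of $\eta_n$ with the pull-back of $\zeta_{n-1}$. As $S$ is sparse, $\pi_n^*\zeta_n$ is eventually independent of $n$ on each set $\{t<b\}$. The limit is $\xi_r$.

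The head and the cross-sections of a tube of stage $n$ retract to points of $X_{n-1}$. So the Chern class of $\xi_r$ on the head and on the cross-sections of $T_i$ is $r_i\chi$.

\stm{2.2. Proposition.} {\em The map $r\mapsto\xi_r$ is an isomorphism of $G$ onto $\Pic(X^*)$.}

\pf Fix $0\le a\le b$. The space $X_0[a,b]$ projects onto the finite graph $E_b=\{\ell\le b\}$ by a homotopy equivalence. We get $X_n[a,b]$ from $X_{n-1}[a,b]$ by attaching a part of $T_i$ for each of the finitely many $i$ of stage $n$ with $t_i\le b$. Since $t$ is nondecreasing and unbounded along rays, this part lies over a nonempty compact interval of the axis. It is attached along that interval and is homotopy equivalent to $P_n$ or $M_n$. The Mayer--Vietoris sequence and the continuity of \v{C}ech cohomology give
\begin{equation}\label{e2}
H^1(X[a,b])=H^1(E_b),\qquad H^2(X[a,b])=\bigoplus_{t_i\le b}\Z/p_i .
\end{equation}
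The first isomorphism is induced by the projection, and the second by restriction to cross-sections.

Let $\xi$ be a line bundle on $X[a,\infty)$. Its Chern class is the same, say $\lambda_i(\xi)\chi$, on all cross-sections of $T_i$ contained in $X[a,\infty)$. By \eqref{e2}, $\lambda(\xi)=(\lambda_i(\xi))_i$ has sparse support. By Lemma~1.1 we obtain a homomorphism $\lambda:\Pic(X^*)\to G$, and $\lambda(\xi_r)=r$.

It remains to show that $\lambda$ is injective. If $\lambda(\xi)=0$, then $\xi$ is trivial on each $X[a,b]$ by \eqref{e2}. The map $H^1(E_{b+1})\to H^1(E_b)$ is onto, because these spaces are graphs. Hence every circle-valued continuous function on $X[a,b]$ extends to $X[a,b+1]$, and so does every unit section of $\xi$. Thus $\xi$ has a unit section on $X[a,\infty)$. By Lemma~1.1 it is trivial on $X^*$.\qed

\bigskip
The next lemma shows that the corona can locate the heads. For sparse $S$, let $D_S$ be the closed set $\bigcup_{i\in S}D_i$.

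\stm{2.3. Lemma.} {\em Let $r\in G$ have infinite support $S$. Then $\xi_r^{\oplus3}$ has no unit section over $D_S^*$, but it has one over every closed subset of $X^*$ disjoint from $D_S^*$.}

\pf For $i\in S$, the top Chern class of $\xi_r^{\oplus3}$ on the head of $T_i$ is $r_i^3\chi^3\ne0$. With Lemma~1.1 this proves the first assertion.

For the second, define closed sets $W_n\subset X_n$ as follows. Put $W_0=X_0$. To get $W_n$, take the preimage of $W_{n-1}$ and remove the open set $(M_n\setminus P_n)\times\{0\}$ from each $T_i$ with $i\in S$ of stage $n$. We construct unit sections $s_n$ of $\zeta_n^{\oplus3}$ over $W_n$, starting with a constant $s_0$. Outside the tubes just mentioned, and on their axes, let $s_n$ be the pull-back of $s_{n-1}$. For each of those tubes, $W_n\cap T_i\subset P_n\times[0,\infty)$ has dimension at most $5$, so by (E) we can extend $s_n$ over it.

Let $W=\bigcap_n\pi_n^{-1}(W_n)$. As $S$ is sparse, $\pi_n^*s_n$ is eventually independent of $n$ on each set $W\cap\{t<b\}$. So $\xi_r^{\oplus3}$ has a unit section over $W$, and hence over $W^*$. Finally $X=W\cup D_S$, so that $X^*=W^*\cup D_S^*$.\qed

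\section{The automorphism group}

Let $h$ be a homeomorphism of $X^*$. By Proposition~2.2, pulling back line bundles gives an automorphism $h^*$ of $G$.

\stm{3.1. Lemma.} {\em There is a permutation $\sigma$ of $I$, preserving stages, such that $\supp h^*r=\sigma(\supp r)$ for all $r\in G$.}

\pf Let $V_n=\{r\in G:p_nr=0\}$. It consists of the elements supported in $\{n\}\times\Gamma$, while $p_nG$ consists of those which vanish there. So $G=V_n\oplus p_nG$, and $h^*$ preserves both summands. It therefore suffices to treat each $V_n$ separately. If $\Gamma$ is trivial, there is nothing more to prove.

In general, we claim that $r,r'\in V_n$ have disjoint supports if and only if $\xi_r\oplus\xi_{r'}$ has a unit section over $X^*$. If $i$ is in both supports, the top Chern class on every cross-section of $T_i$ is $r_ir_i'\chi^2\ne0$, so there is no such section. Conversely, $\xi_r$ is trivial outside the closed set $\pi_n^{-1}(\bigcup_{i\in\supp r}T_i)$, and likewise for $r'$. If the supports are disjoint, so are these two closed sets, and a partition of unity gives a nonvanishing section of the sum.

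Thus $h^*$ and its inverse preserve disjointness of supports in $V_n$. They then preserve inclusion of supports, because $\supp r\subset\supp r'$ exactly when every element disjoint from $r'$ is disjoint from $r$. So $h^*$ induces an order automorphism of the power set of $\{n\}\times\Gamma$, and this comes from a permutation.\qed

\stm{3.2. Lemma.} {\em A set $S\subset I$ is sparse if and only if $\sigma(S)$ is. If $S$ is sparse and infinite, then $h(D_{\sigma(S)}^*)$ meets $D_S^*$.}

\pf The sparse sets are the supports of the elements of $G$, which proves the first assertion. Choose $r$ with support $S$. By Lemmas~2.3 and 3.1, $(h^*\xi_r)^{\oplus3}$ has no unit section over $D^*_{\sigma(S)}$. Hence $\xi_r^{\oplus3}$ has none over $h(D^*_{\sigma(S)})$. By Lemma~2.3 again, this set meets $D_S^*$.\qed

\stm{3.3. Theorem.} {\em For every countable group $\Gamma$ there is a connected, locally connected, locally compact, second countable space $X$ of dimension $6$, with connected nonempty remainder, such that the automorphism group of $C_b(X)/C_0(X)$ is isomorphic to $\Gamma$. In particular, there is a separable non-unital $C^*$-algebra whose corona has no automorphism except the identity.}

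\pf Take the space $X$ of Section~2. The action of $\Gamma$ on $X^*$ is faithful, since each $\gamma\ne1$ moves the closed set $\{e\}\times[0,\infty)$ off itself.

Let $h$ be a homeomorphism of $X^*$. By Proposition~2.1 and Lemma~3.2, we may apply Lemma~1.2 to $A_i=D_{\sigma(i)}$ and $B_i=D_i$. So $h$ is induced by a map $\theta$, defined on some $X[a,\infty)$, whose graph consists of limits of sets $A_i\times B_i$. Since $\sigma$ preserves stages, $B_i$ is a translate of $A_i$. The orbit relation of a proper action is closed, so $\theta(x)\in\Gamma x$ for all $x$.

The closed sets $\{x\in X[a,\infty):\theta(x)=\gamma x\}$, for $\gamma\in\Gamma$, thus cover $X[a,\infty)$. They are disjoint and locally finite, because the action is free and proper. As $X[a,\infty)$ is connected, just one of them is nonempty. Hence $h$ is induced by an element of $\Gamma$.\qed

\stm{3.4. Corollary.} {\em There is a separable $C^*$-algebra whose corona is noncommutative and has only inner automorphisms.}

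\pf Take $\Gamma$ trivial and consider $C_0(X)\otimes M_2(\mathbb C)$. An automorphism $\alpha$ of its corona fixes the centre $C(X^*)$ pointwise. The projection $\alpha(e_{11})$ defines a line bundle $\xi$ with $\xi\oplus\xi$ trivial. Taking determinants, $\xi\otimes\xi$ is trivial. Since $G$ has no $2$-torsion, $\xi$ is trivial, so there is $v$ with $v^*v=e_{11}$ and $vv^*=\alpha(e_{11})$. The unitary $\sum_j\alpha(e_{j1})ve_{1j}$ implements $\alpha$.\qed

\section{The Lelek fan}

Let $C$ be the Cantor set and let $\varphi:C\to[0,\infty]$ be lower semicontinuous and not identically infinite. In this section
\[
X=\{(c,s)\in C\times[0,\infty):s\ge\varphi(c)\}.
\]
If $\varphi(c)<\infty$, the {\em hair} of $c$ is $\{c\}\times[\varphi(c),\infty)$, and its {\em endpoint} is $e(c)=(c,\varphi(c))$. We assume that the endpoints are dense in $X$. Then $\hat X$ is the Lelek fan. By \cite{AO}, the Julia set of $\lambda e^z$, for $0<\lambda<1/e$, is homeomorphic to such a space $X$.

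Let $L_k$ be the compact set $\{\varphi\le k\}$, give $L=\bigcup_kL_k$ the inductive limit topology, and let $\pi:X\to L$ be the projection. Disjoint closed subsets of $L$ can be separated by a clopen set, built successively on the $L_k$. Let $\Sigma$ be the Stone space of the algebra of clopen subsets of $L$. It contains $L$.

A projection in $C(X^*)$ is represented by a clopen subset of some $X\cap\{s\ge k\}$. Such a set is a union of tails of hairs, so it agrees there with $\pi^{-1}(U)$ for a unique clopen $U\subset L$. Thus the clopen algebras of $X^*$ and $L$ are the same. We obtain a continuous surjection $X^*\to\Sigma$, and every homeomorphism of $X^*$ covers a homeomorphism of $\Sigma$.

\stm{4.1. Lemma.} {\em A homeomorphism $g$ of $\Sigma$ maps each $L_k$ into some $L_m$.}

\pf No sequence of distinct points $z_n\in\Sigma\setminus L_n$ converges. Indeed, suppose one did. After omitting at most one term, we could choose disjoint clopen neighbourhoods $U_n$ of the $z_n$ with $U_n\cap L_n=\emptyset$. The union of the sets $U_n\cap L$ with $n$ even would be clopen in $L$, and it would separate the even terms from the odd ones.

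Since $g(L_{k+1})$ is compact and metrizable, it follows that $g(L_{k+1})\setminus L_m$ is finite for some $m$. By density of the endpoints, every point of $L_k$ is a limit point of $L_{k+1}$. Hence $g(L_k)\subset L_m$.\qed

\bigskip
Call a point of $X^*$ a {\em tip} if it has a neighbourhood within which the continua containing the point form a chain under inclusion. Homeomorphisms preserve tips.

\stm{4.2. Lemma.} {\em Let $c_n\in L$ be distinct, with $\varphi(c_n)\to\infty$. Put $\Delta=\{e(c_n):n\in\N\}$, and let $\Lambda$ be the closure of $\{c_n:n\in\N\}$ in $\Sigma$. Then $\Delta^*$ is the set of tips lying over $\Lambda$.}

\pf We start with an observation.

\medskip\noindent
(O) {\em If a closed set $F\subset X$ misses the hairs of all the $c_n$, and $s\le\varphi(c)+2$ on $F$, then no point of $F^*$ lies over $\Lambda$.}

\medskip\noindent
Indeed, each $\pi(F)\cap L_k$ is compact. So $\pi(F)$ is closed in $L$, and a clopen set separates it from the closed set $\{c_n:n\in\N\}$.

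Let $z\in\Delta^*$ be the limit of the $e(c_n)$ along an ultrafilter $\omega$. It lies over $\Lambda$. Choose clopen neighbourhoods $C_n\subset C$ of the $c_n$ on which $\varphi>\varphi(c_n)-1$, and put
\[
F=X\cap\bigcup_n\big(C_n\times[0,\varphi(c_n)+1]\big).
\]
This set is closed, $F^*$ is a neighbourhood of $z$, and $s\le\varphi(c)+2$ on $F$. It meets the hair of $c_n$ in an arc $J_n$ starting at $e(c_n)$. A continuum through $z$ lies over a single point of $\Lambda$. If it is contained in $F^*$, then by (O) it is contained in $(\bigcup_nJ_n)^*$. Being connected, it is then contained in $(\bigcup_{n\in N}J_n)^*$ for every $N\in\omega$.

Suppose $K_1,K_2$ are two such continua, with $y_1\in K_1\setminus K_2$ and $y_2\in K_2\setminus K_1$. Choose closed $F_1,F_2\subset\bigcup_nJ_n$ with $y_j\in F_j^*$ and $F_1^*\cap K_2=F_2^*\cap K_1=\emptyset$. Both sets meet $J_n$ for $\omega$-almost all $n$. By symmetry we may assume that, for $n$ in some $N\in\omega$, the lowest point $a_n$ of $F_1\cap J_n$ is not above that of $F_2\cap J_n$. Let $H_-$ and $H_+$ be the unions, over $n\in N$, of the closed parts of $J_n$ below and above $a_n$. Then $H_-^*$ and $H_+^*$ cover $K_2$ and contain $z$ and $y_2$ respectively. Their intersection lies in $F_1^*$, which misses $K_2$. This contradicts the connectedness of $K_2$. So $z$ is a tip.

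Now let $y\notin\Delta^*$ lie over $\Lambda$, and let $V$ be a neighbourhood of $y$. Choose closed sets $F,F'\subset X\cap\{s\ge1\}$, with $F$ in the interior of $F'$ relative to $X$, such that
\[
y\in F^*,\qquad F'^*\subset V,\qquad F'\cap\Delta=\emptyset .
\]
Choose $0=s_0<s_1<\dots\to\infty$, with steps at most $1/2$, and so fine that
\[
X\cap(\{c\}\times[s_{k-1},s_{k+2}])\subset F'
\]
whenever $(c,s)\in F$ and $s\in[s_k,s_{k+1}]$. Let $F_k$ be the compact set of those $(c,s)\in F$ with $s\in[s_k,s_{k+1}]$ and $\varphi(c)\le s_{k-1}$. The set $F\setminus\bigcup_kF_k$ misses the hairs of the $c_n$, because $F'\cap\Delta=\emptyset$, and on it $s\le\varphi(c)+1$. By (O), $y\in(\bigcup_kF_k)^*$. This remains true when $k$ is restricted to a suitable residue class modulo $4$.

Let $Z$ be the disjoint sum of the sets $\pi(F_k)$ for $k$ in this class. Sending $-1,0,1,2$ to $s_{k-1},s_k,s_{k+1},s_{k+2}$ embeds $Z\times[-1,2]$ as a closed subset of $F'$, with $y\in(Z\times[0,1])^*$. Let $w\in Z^*$ be the image of $y$.

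For a compact interval $J$, the fibre of $(Z\times J)^*$ over $w$ is connected. To see this, let a real $f\in C_b(Z\times J)$ take both signs on the fibre. Then $w$ is in the closures of the projections of $\{f\ge0\}$ and $\{f\le0\}$. So it is in the closure of their intersection, which is the projection of $\{f=0\}$. Hence $f$ has a zero on the fibre.

The fibres for $J=[-1,1]$ and $J=[0,2]$ are therefore continua in $V$ through $y$. Neither contains the other, since the second coordinate takes the value $-1$ only on the first and the value $2$ only on the second. So $y$ is not a tip.\qed

\stm{4.3. Theorem.} {\em Let $X$ be the Lelek fan without its vertex, for instance the Julia set of $\lambda e^z$ with $0<\lambda<1/e$. Then every homeomorphism of $X^*$ is trivial. In particular, $C_b(X)/C_0(X)$ has at most $2^{\aleph_0}$ automorphisms.}

\pf Let $h$ be a homeomorphism of $X^*$, covering the homeomorphism $g$ of $\Sigma$. By Lemma~4.1, applied to $g$ and $g^{-1}$, $g$ permutes $L$, and $\varphi(c_n)\to\infty$ if and only if $\varphi(g(c_n))\to\infty$. For such a sequence of distinct points, Lemma~4.2 shows that $h$ maps $\{e(c_n):n\in\N\}^*$ onto $\{e(g(c_n)):n\in\N\}^*$. Now apply Lemma~1.2 to the fine families $A_c=\{e(c)\}$ and $B_c=\{e(g(c))\}$, indexed by $c\in L$.\qed

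\section{Commutants modulo a normed ideal}

Let $Y$ be the vertex set of a rooted locally finite tree in which every vertex has at least three children. Write $d$ for the path metric and $\partial Y$ for the space of ends. Let $C_h(Y)$ be the algebra of bounded functions on $Y$ whose increments along edges tend to $0$ at infinity. The {\em Higson corona} $\nu Y$ is the spectrum of $C_h(Y)/c_0(Y)$. For $A\subset Y$, we now write $A^*$ for the set of its accumulation points in $\nu Y$.

Two sets $A,B$ {\em diverge} if for each $R$ only finitely many pairs in $A\times B$ are within distance $R$. In this case $d(\cdot,A)/(d(\cdot,A)+d(\cdot,B))$, defined off a finite set, is in $C_h(Y)$, so $A^*\cap B^*=\emptyset$. If $u_n,v_n\to\infty$ and $d(u_n,v_n)\to\infty$, then $\{u_n\}$ and $\{v_n\}$ diverge along a subsequence.

Projections in $C(\nu Y)$ are given by sets with finite edge boundary, so they correspond to the clopen subsets of $\partial Y$. This gives a surjection $\nu Y\to\partial Y$, whose fibres we denote by $Z_a$. Every homeomorphism of $\nu Y$ covers a homeomorphism of $\partial Y$.

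\stm{5.1. Proposition.} {\em Every homeomorphism $h$ of $\nu Y$ is induced by a quasi-isometry of $Y$. If $h$ covers the identity of $\partial Y$, then $h$ is the identity.}

\pf Let $h$ cover $g$. For each vertex $v$ choose three children, and three ends $a_1(v),a_2(v),a_3(v)$, one beyond each child, so that no end is chosen twice. These ends span an infinite tripod $\Theta_v$ with centre $v$. Let $\Theta'_v$ be the tripod spanned by their images under $g$, and let $m(v)$ be its centre. We claim that every sequence of distinct vertices has a subsequence for which $m(v_n)\to\infty$ and
\begin{equation}\label{e3}
h(\{v_n\}^*)\subset\{m(v_n)\}^*.
\end{equation}

We may assume that $v_n$ converges to an end $a$ different from all the $a_j(v_n)$. Then $\Theta_{v_n}\to a$ and $\Theta'_{v_n}\to g(a)$. Passing to a further subsequence, we may assume that
\[
d(\Theta_{v_k},\Theta_{v_n})\ge n\quad\text{and}\quad d(\Theta'_{v_k},\Theta'_{v_n})\ge n\qquad(k<n).
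\]
Let $R_j$ be the union over $n$ of the $j$-th legs of the tripods $\Theta'_{v_n}$, centres included.

We first show that $h(\{v_n\}^*)\subset(R_1\cup R_2)^*$. If not, there is an infinite $N$ such that $\{v_n:n\in N\}^*$ is disjoint from $K=h^{-1}((R_1\cup R_2)^*)$. It is also disjoint from all the fibres $Z_{a_j(v_n)}$, since it lies in $Z_a$. Adding up countably many Urysohn functions, we find $\psi\ge0$ in $C_h(Y)$ which vanishes at the $v_n$ with $n\in N$, and which is strictly positive on $K$ and on those fibres.

Let $\epsilon(v)$ be $-1$ raised to the number of $n\in N$ for which the path from the root to $v$ passes through the first chosen child of $v_n$. The sign changes only across edges at the $v_n$, so $f=\epsilon\psi$ is in $C_h(Y)$. It has no zero on $K$. Since the tripods are disjoint, it has opposite strict signs on $Z_{a_1(v_n)}$ and $Z_{a_2(v_n)}$ for $n\in N$. A real function representing $f\circ h^{-1}$ therefore changes sign along the line formed by the first two legs of $\Theta'_{v_n}$. These lines tend to infinity, so $f\circ h^{-1}$ has a zero on $(R_1\cup R_2)^*$. This is a contradiction.

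The same holds for the other two pairs of legs. So each point $z$ of $h(\{v_n\}^*)$ lies in $R_i^*\cap R_j^*$ for some $i\ne j$. Suppose $z\notin\{m(v_n)\}^*$, and take a real $\psi\in C_h(Y)$ with $\psi(z)=1$ and $\psi(m(v_n))=0$ for all $n$. The sets $R_i\cap\{\psi\ge1/2\}$ and $R_j\cap\{\psi\ge1/2\}$ diverge, but both accumulate at $z$. This contradiction proves \eqref{e3}.

If $f,f'\in C_h(Y)$ and $f'$ represents $f\circ h$, then $f'-f\circ m\in c_0(Y)$. Otherwise $f'$ and $f\circ m$ would have different limits along some sequence, against \eqref{e3}. So $m$ induces $h$. If $g$ is the identity, then so is $m$, and hence so is $h$.

Finally, $m$ is Lipschitz. Otherwise there would be edges $(u_n,v_n)$ with $\{m(u_n)\}$ and $\{m(v_n)\}$ diverging, and then $f\circ m\notin C_h(Y)$ for some $f\in C_h(Y)$. Similarly $h^{-1}$ is induced by a Lipschitz map $m'$. As $mm'$ and $m'm$ induce the identity, the same argument shows that they move vertices a bounded distance.\qed

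\stm{5.2. Proposition.} {\em The tree can be chosen so that $\nu Y$ has no homeomorphism except the identity.}

\pf Start with the rooted ternary tree. At step $k$, choose a vertex $w_k$ other than the root, at least twice as deep as $w_{k-1}$. Attach new ternary trees to it, so that it has $d_k=(k+2)!$ children. We arrange that every vertex, old or new, has infinitely many of the $w_k$ as descendants. Then every end is an accumulation point of the $w_k$, so $\{w_k\}^*$ maps onto $\partial Y$. Also, for each $R$, only finitely many balls of radius $R$ contain two of the $w_k$.

Let $m$ be a quasi-isometry inducing $h$, with quasi-inverse $m'$. Choose $R$ so that vertices at distance at least $2R$ have distinct images. There are $d_k$ vertices at distance $R$ from $w_k$ and at distance $2R$ from one another. Hence the ball about $m(w_k)$ of some fixed radius has at least $d_k$ points.

For large $k$ this ball contains at most one $w_l$. It has at most $Cd_l$ points if it contains $w_l$, and at most $C$ points if it contains none, where $C$ does not depend on $k$. Since $d_k/d_{k-1}\to\infty$, for large $k$ it contains a $w_l$ with $l\ge k$. In the same way $m'(w_l)$ is at bounded distance from some $w_{l'}$ with $l'\ge l$. But $m'(w_l)$ is also at bounded distance from $w_k$. So $l'=l=k$ for large $k$.

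Thus $m$ moves the $w_k$ a bounded distance, and $h$ fixes $\{w_k\}^*$ pointwise. Then $h$ covers the identity of $\partial Y$, and Proposition~5.1 applies.\qed

\bigskip
Let $s_j(Q)$ denote the singular values of $Q$, and let $\cI$ be the closure of the finite rank operators in the symmetric norm
\[
|Q|_\cI=\sup_{j\ge1}\ j^{-1/2}(s_1(Q)+\dots+s_j(Q)).
\]
This is the separable part of the weak Hilbert--Schmidt class. It contains the trace class $\cC_1$, and its elements satisfy $s_j(Q)=o(j^{-1/2})$.

\stm{5.3. Proposition.} {\em For every tree $Y$ as above there is a finite tuple $\tau$ of hermitian operators with $k_\cI(\tau)=0$ and $\cE/\cK(\tau;\cI)\cong C(\nu Y)$.}

\pf List the edges as $(u_k,v_k)$, $k\ge1$. The group $SL_3(\Z)$ has property (T) \cite{BHV}. It also has finite-dimensional irreducible unitary representations of arbitrarily large dimension, for instance on the functions of mean zero on the projective planes over prime fields. Choose pairwise inequivalent ones on spaces $\cH_v$, $v\in Y$. We take them large enough to allow partial isometries $V_k$ of rank $4^k$, from $\cH_{u_k}$ to $\cH_{v_k}$, whose initial and final spaces are all mutually orthogonal.

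Let $U$ be the direct sum representation on $\cH=\bigoplus_v\cH_v$, and let $F$ be a finite symmetric generating set containing $1$. Let $\tau$ consist of the real and imaginary parts of the $U_g$, $g\in F$, together with
\[
A=\sum_k2^{-k}(V_k+V_k^*).
\]
Let $\ell^\infty(Y)$ act by scalars on the $\cH_v$. Define $\Phi:\cB(\cH)\to\ell^\infty(Y)$ by taking normalized traces of the diagonal blocks, and put
\[
\Psi(Q)=|F|^{-1}\sum_{g\in F}U_gQU_g^* .
\]
Both maps are contractive on $\cB(\cH)$ and on $\cC_1$, and $\Phi\Psi=\Psi\Phi=\Phi$. On the Hilbert--Schmidt class $\cC_2$, Schur's lemma shows that $\Phi$ is the orthogonal projection onto the invariant operators. By property (T), and since $1\in F$, the norm $\epsilon_N$ of $\Psi^N-\Phi$ on $\cC_2$ tends to $0$.

We transfer this estimate to $\cI$. Let $|Q|_\cI\le1$, so that $s_i(Q)\le i^{-1/2}$. Given $j$ and $0<\delta<1$, cut the Schmidt expansion of $Q$ at $\delta j$ and $j/\delta$. This gives $Q=Q_1+Q_2+Q_3$ with
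\[
|Q_1|_1\le2\sqrt{\delta j},\qquad|Q_2|_2\le1/\delta,\qquad\|Q_3\|\le\sqrt{\delta/j}.
\]
So the sum of the first $j$ singular values of $(\Psi^N-\Phi)Q$ is at most $\sqrt j\,(6\sqrt\delta+\epsilon_N/\delta)$. Choosing first $\delta$ and then $N$, we make $\Psi^N-\Phi$ an operator of norm at most $1/2$ on $\cI$.

Let $B\in\cE(\tau;\cI)$. Then $Q=B-\Psi^NB$ is in $\cI$ and $\Phi Q=0$. Therefore
\[
B-\Psi^{Nk}B=\sum_{l=0}^{k-1}(\Psi^N-\Phi)^lQ
\]
converges in $\cI$ as $k\to\infty$. Each block of $\Psi^{Nk}B$ converges to the corresponding block of $\Phi B$. It follows that $B-\Phi B\in\cI$.

It remains to decide which $f\in\ell^\infty(Y)$ commute with $A$ modulo $\cI$. Put $\delta_k=|f(u_k)-f(v_k)|$. The singular values of $[f,A]$ are the numbers $2^{-k}\delta_k$, each repeated $2\cdot4^k$ times. Since $s_j(A)\le2j^{-1/2}$, we get
\[
|[f,A]|_\cI\le4\sup_k\delta_k ,
\]
and truncating the sum shows that $[f,A]\in\cI$ if $\delta_k\to0$. The converse follows from $s_{4^k}([f,A])\ge2^{-k}\delta_k$. Thus
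\[
\cE(\tau;\cI)=C_h(Y)+\cI,\qquad\cK(\tau;\cI)=c_0(Y)+\cI,
\]
and the quotient is $C(\nu Y)$.

Finally, let $|v|$ be the depth of $v$ and put $f_N(v)=\min(1,\max(0,2-|v|/N))$. These operators have finite rank, increase to $I$, commute with $U$, and satisfy $|[f_N,A]|_\cI\le4/N$. So $k_\cI(\tau)=0$.\qed

\bigskip
Propositions~5.2 and 5.3, with the theorem of \cite{Vo} recalled in Section~1, give the following.

\stm{5.4. Theorem.} {\em There are a normed ideal $\cI$, in which the finite rank operators are dense, and a finite tuple $\tau$ of hermitian operators with $k_\cI(\tau)=0$, such that $\cE/\cK(\tau;\cI)$ is an infinite-dimensional, countably degree-1 saturated $C^*$-algebra with no automorphism except the identity.}

\section{Concluding remarks}

The spaces of Theorem~3.3 are locally connected but not locally contractible, whereas manifolds have many automorphisms of their coronas under CH \cite{Vi1}. It would be interesting to know on which side the absolute neighbourhood retracts fall.

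Proposition~5.1 applies to the Cayley tree of the free group on two generators. So every homeomorphism of the Higson corona of this group is induced by a quasi-isometry, in ZFC. One may ask for which other finitely generated groups this is true.

The ideal in Theorem~5.4 was chosen because blocks of geometrically growing rank span a copy of $c_0$ in it. We do not know whether that theorem holds for a Schatten class.

\end{document}
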